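\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}\def\N{\mathbb{N}}\def\R{\mathbb{R}}\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}\def\E{\mathbb{E}}\def\1{\mathbf{1}}
\def\cW{\mathcal{W}}\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}
\def\cP{\mathcal{P}}\def\cQ{\mathcal{Q}}\def\cA{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

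\title{Undecidability of translational multi-tilings of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52C23, 03B25, 05B45}

\begin{abstract}
A finite set $F\subset\Z^2$ tiles at level $k$ if some family of its translates, with repetitions allowed, covers every point exactly $k$ times. We prove that no algorithm decides, given $F$ and $k$, whether this happens. Thus a single translational tile can simulate a Turing machine already in $\Z^2$, and in the Euclidean plane. By results of Bhattacharya and of Greenfeld--Tao, the problem becomes decidable if $k=1$, if repetitions are forbidden, or if negative multiplicities are permitted. The multiplicities in our construction are bounded by an absolute constant. As a consequence, multi-tilings \emph{without} repetitions are undecidable in $\Z^2\times G_0$ for all but finitely many finite Abelian groups $G_0$.
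\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The decision problem for tilings was raised by Wang \cite{wang}, and Berger \cite{berger} showed that it has no algorithmic solution for finite sets of tiles in the plane. Whether translates of \emph{one} tile could be equally complicated remained unclear for a long time. Greenfeld and Tao constructed an aperiodic translational tile \cite{GT22}. They then proved \cite{GT23} that it is undecidable whether one tile tiles a periodic subset of $\Z^2\times G_0$, where the finite Abelian group $G_0$ is part of the input. Very recently, an aperiodic tile in $\Z^3$ was announced in \cite{openai}, and Demaine and Langerman \cite{DL} proved undecidability in $\Z^3$.

In the plane itself, the known results on one translational tile point the other way. Bhattacharya \cite{bhatt} proved that every tile of $\Z^2$ has a periodic tiling, so that the tiling problem there is decidable; see also \cite{GT20}. Decidability in $\R^2$ is known for rational polygonal sets \cite{rational} and for axis-parallel polygonal sets with algebraic vertices \cite{axis}. In this paper we show that dimension two is nevertheless undecidable as soon as one passes from tilings to multi-tilings.

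\subsection{Translational multi-tilings}
Let $F\subset\Z^2$ be finite and let $k\geq1$ be an integer. A \emph{tiling by $F$ at level $k$} is a solution $a\colon\Z^2\to\N=\{0,1,2,\dots\}$ of the equation
\begin{equation}\label{eq:tile}
\1_F*a=k.
\end{equation}
Here $a(y)$ is the number of times that the translate $F+y$ is used. Allowing a multiset of translations is the usual convention in the geometric literature on multiple tilings; see \cite{kol,GRS,liu}.

\begin{example}
The set $F=\{0,1\}\times\{0\}$ tiles at level $3$. On every row, let $a$ alternate between $1$ and $2$, or between $0$ and $3$, choosing the pattern separately for each row. No solution takes values in $\{0,1\}$.
\end{example}

\subsection{Undecidability and aperiodicity}
By compactness, the non-existence of a solution to \eqref{eq:tile} can always be detected in finite time. The existence of a \emph{periodic} solution, that is, one invariant under a subgroup of finite index, can be detected as well. So, as Wang observed, a periodicity theorem yields an algorithm.

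Such theorems are available for each of the neighbouring problems. If $a$ may take non-negative real values, then a constant solves \eqref{eq:tile}. Greenfeld and Tao \cite{GT25} proved that if \eqref{eq:tile} has a bounded solution with values in $\Z$, then it has a periodic one. In the hardest theorem of that paper they proved the same for solutions with values in $\{0,1\}$. To our knowledge, the case of values in $\N$ has remained open.

\subsection{Results}

\begin{theorem}[Undecidability of multi-tilings in $\Z^2$]\label{thm:main}
No algorithm decides, given a finite set $F\subset\Z^2$ and an integer $k\geq1$, whether \eqref{eq:tile} has a solution $a\colon\Z^2\to\N$. Moreover, there is an absolute constant $K$ such that, for each fixed $K'\geq K$, the same is true of solutions $a\colon\Z^2\to\{0,\dots,K'\}$.
\end{theorem}

The region to be tiled is the whole lattice and the level is constant. Wang's observation gives at once:

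\begin{corollary}[Aperiodicity]
There are a finite set $F\subset\Z^2$ and an integer $k$ such that $F$ tiles at level $k$, but no tiling by $F$ at level $k$ is periodic.
\end{corollary}

The theorem transfers to the Euclidean plane.

\begin{corollary}[Undecidability in $\R^2$]\label{cor:plane}
No algorithm decides, given a finite union $\Omega\subset\R^2$ of lattice unit squares and an integer $k$, whether some multiset of real translates of $\Omega$ covers almost every point exactly $k$ times.
\end{corollary}

The bound on the multiplicities lets us dispense with repetitions at the cost of a fixed finite factor, whose group structure is irrelevant.

\begin{corollary}[Multi-tilings without repetitions]\label{cor:groups}
Let $G=\Z^2\times G_0$, where $G_0$ is any fixed finite Abelian group with $|G_0|\geq K$. No algorithm decides, given a finite set $F\subset G$ and an integer $k$, whether $\1_F*\1_A=k$ for some set $A\subset G$.
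\end{corollary}

The problem in Corollary \ref{cor:groups} makes sense in every finitely generated Abelian group. In rank at most one it is decidable, being a question about a one-dimensional subshift of finite type. It is decidable in $\Z^2$ by \cite{GT25}, and undecidable in rank at least three by \cite{DL}. Its status is therefore now known for all but finitely many groups.

Our results have three limitations: the level $k$ is part of the input, the constant $K$ is enormous, and the tile is not connected.

\subsection{The scope of the argument}
A bounded solution of a convolution equation in $\Z^2$ is, up to a constant, a sum of functions that are each periodic in one direction \cite{KS,GT20}. Information can thus be stored only on lines. In \cite{GT22,GT23}, the fibre $G_0$ over a point is used to impose an arbitrary relation on the lines through that point. In $\Z^2$ there is no fibre, and lines in different directions interact only through the single inequality $a(y)\geq0$.

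We therefore test a different inequality at each point, chosen in a pseudorandom way. A line has to commit to its contents once and for all, while it takes part in many tests. It follows that the full relation holds at \emph{most} points. The paper is organized around this idea.

\begin{itemize}
\item In Section \ref{sec:sudoku} we show that a variant of the two-prime Sudoku puzzle of \cite{GT23} remains undecidable when a small proportion of its constraints may fail at every scale.
\item In Section \ref{sec:ineq} we encode this puzzle by one inequality at each point. The encoding involves a prescribed periodic term, which depends only on the row.
\item In Section \ref{sec:force} we remove this term. We add to each row an arithmetic progression of generic density, so that the level of the tiling forces the term to appear.
\item In Section \ref{sec:single} we merge the resulting equations into one equation of the form \eqref{eq:tile}.
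\end{itemize}

The puzzle, and the classification of its exact solutions, come from \cite{GT23}, which builds on work of Aanderaa and Lewis \cite{AL}. Lemma \ref{lem:blr} is a form of the linearity test of Blum, Luby and Rubinfeld \cite{BLR}. Lemma \ref{lem:sparse} is in the spirit of the theory of short vanishing sums of roots of unity \cite{LL}. The idea of merging several tiling equations into one is from \cite{GT21,GT22}.

\subsection{Notation}
Points of $\Z^2$ are written $y=(x,t)$, and we call $t$ the \emph{row} of $y$. We put $e_1=(1,0)$, $e_2=(0,1)$ and $\ell_n(x,t)=x+nt$. For $v\in\Z^2$ and $Q\geq1$, let
\[
\Delta_v=\delta_0-\delta_v,\qquad \Phi_Q(v)=\delta_0+\delta_v+\dots+\delta_{(Q-1)v}.
\]
Densities in $\Z$ and upper densities in $\Z^2$ are taken along $[-T,T]$ and $[-T,T]^2$.

For a prime $p$ and an integer $m\neq0$, let $\nu_p(m)$ be the exponent of $p$ in $m$, and let $f_p(m)\in\F_p^\times$ be the residue of $m/p^{\nu_p(m)}$. We set $\nu_p(0)=\infty$. If $\nu_p(m)\leq1$, then $f_p(m)$ depends only on $m$ modulo $p^2$.

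\section{A Sudoku puzzle that tolerates errors}\label{sec:sudoku}

\subsection{The puzzle}
Fix a Turing machine with a one-way tape whose halting problem on unary inputs is undecidable. The standard encoding of its space-time diagrams by Wang tiles \cite{wang,robinson} provides a finite set $\cW$ of \emph{pips}, relations $\cR_1,\cR_2\subset\cW^2$, and three distinct pips $\omega_0,\omega_1,\omega_2$. These three represent the initial end cell carrying the head, an input cell and a blank cell. Call an integer $r\geq2$ \emph{solvable} if there is a function $\cT\colon\N^2\to\cW$ with $(\cT(s),\cT(s+e_l))\in\cR_l$ for all $s\in\N^2$ and $l=1,2$, and with
\begin{equation}\label{eq:bottom}
\cT(0,0)=\omega_0,\qquad \cT(a,0)=\omega_1\ \ (0<a<r),\qquad \cT(a,0)=\omega_2\ \ (a\geq r).
\end{equation}
This happens exactly when the machine runs forever on the input of length $r-1$. Solvability is therefore undecidable.

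Let $p_1=1009$, $p_2=1013$, $q=p_1p_2$, $N=q^2$ and $\nu=(\nu_{p_1},\nu_{p_2})$. The alphabet
\[
\Sigma=\F_{p_1}^\times\times\F_{p_2}^\times\times\cW
\]
does not depend on $r$. An \emph{array} is a function $U=(g_1,g_2,w)\colon\{1,\dots,N\}\times\Z\to\Sigma$. Its \emph{columns} are the sequences $U(n,\cdot)$, and its \emph{word at $y\in\Z^2$} is $n\mapsto U(n,\ell_n(y))$.

The input enters through the moduli $Q_1=p_1^r$ and $Q_2=p_2$. A \emph{label} is a pair $\kappa=(\kappa_1,\kappa_2)\in\Z/Q_1\Z\times\Z/Q_2\Z$. Let $\omega(\kappa_1)$ be $\omega_0$ if $p_1\nmid\kappa_1$, be $\omega_2$ if $\kappa_1=0$, and be $\omega_1$ otherwise.

\begin{definition}[Admissible words]\label{def:adm}
A word $(g_1(n),g_2(n),w(n))_{n=1}^N$ is \emph{$\kappa$-admissible} if there are integers $A,B$ and pips $w_0,w_{e_1},w_{e_2}$, together called a \emph{witness}, such that for $l=1,2$:
\begin{itemize}
\item[(i)] $p_l$ does not divide both $A$ and $B$, and $g_l(n)=f_{p_l}(An+B)$ whenever $\nu_{p_l}(An+B)\leq1$;
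\item[(ii)] $(w_0,w_{e_l})\in\cR_l$, and $w(n)=w_{\nu(An+B)}$ whenever $\nu(An+B)\in\{0,e_1,e_2\}$;
\item[(iii)] if $p_l\nmid\kappa_l$, then $A\equiv\kappa_l\pmod{p_l}$;
\item[(iv)] if $A$ is coprime to $q$ and $\kappa_2\neq0$, then $w_0=\omega(\kappa_1)$.
\end{itemize}
\end{definition}

\begin{lemma}[Exact solutions]\label{lem:exact}
If $r$ is solvable, then there is an array whose word at each point $(x,t)$ is $(t,t)$-admissible.
\end{lemma}

\begin{proof}
Put $U(n,m)=(f_{p_1}(m),f_{p_2}(m),\cT(\nu(m)))$ for $m\neq0$, and $U(n,0)=(1,1,\omega_0)$. At the origin take $A=0$, $B=1$ and $w_s=\cT(s)$. At any other point, let $d_l=\min(\nu_{p_l}(x),\nu_{p_l}(t))$. Choose $(A,B)\equiv(t,x)/p_l^{d_l}\pmod{p_l^2}$ for $l=1,2$, and let $w_s=\cT((d_1,d_2)+s)$. Then (i)--(iii) hold. Under the hypotheses of (iv) we have $(d_1,d_2)=(\nu_{p_1}(t),0)$, so (iv) follows from \eqref{eq:bottom}.
\end{proof}

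For $y_0\in\Z^2$ and $D=p_1^ap_2^b$, the \emph{zoom} of $U$ at $y_0$ by $D$ is the array $U(n,\ell_n(y_0)+Dm)$. Its word at $y$ is the word of $U$ at $y_0+Dy$.

Call a sequence $\sigma$ over a finite alphabet \emph{generic} if, for each $D\geq1$, the sequence $m\mapsto(\sigma(m),m\bmod D)$ is generic, in both time directions, for an ergodic shift-invariant measure. By the ergodic theorem, almost every realization of a stationary process is generic. The restriction of a generic sequence to an arithmetic progression is generic.

\begin{theorem}[Approximate solutions]\label{thm:robust}
There is an absolute constant $\eps>0$ with the following property. Let $U$ be an array with generic columns, and let $\pi_l$ be any permutation of $\Z/Q_l\Z$ for $l=1,2$. Call $(x,t)$ \emph{valid} if its word is $(\pi_1(t),\pi_2(t))$-admissible. Suppose that the invalid points have relative upper density at most $\eps$ in every coset of every lattice $p_1^ap_2^b\Z^2$. Then $r$ is solvable.
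\end{theorem}

The proof occupies the rest of the section. Implied constants are absolute and $\eps$ is sufficiently small. A point of a zoom is valid if the corresponding point of $U$ is.

\subsection{Independence of adjacent columns}
A \emph{local function} of a column is a function of $m$ that depends only on $m$ modulo some integer and on the entries within a bounded distance of $m$. The level sets of a local function have densities.

Since $(\ell_n,\ell_{n+1})$ is a unimodular coordinate system on $\Z^2$, local functions $u,v$ of columns $n,n+1$ give functions $u(\ell_n(y))$, $v(\ell_{n+1}(y))$ that are independent with respect to density. In particular, if these agree outside a set of density $\delta<1/3$, then $u$ and $v$ each agree with one and the same constant outside a set of density at most $\delta$. The same holds after restricting $\ell_n$ and $\ell_{n+1}$ to given residue classes.

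\begin{lemma}[Linearity test]\label{lem:blr}
Let $u,v$ be local functions of columns $n,n'$, where $|n-n'|=1$, with values in a finite Abelian group. Let $d\in\Z^2$ satisfy $\ell_{n'}(d)=1$. Suppose that $u(\ell_n(y))+v(\ell_{n'}(y))$ agrees with a $d$-periodic function outside a set of upper density at most $\delta<1/6$. Then $v$ agrees with an affine function $em+c$ outside a set of density at most $2\delta$.
\end{lemma}

\begin{proof}
Fix $h\in\Z$ and compare the points $y$ and $y+hd$. By independence, there is $e(h)$ such that $v(m+h)-v(m)=e(h)$ outside a set of density at most $2\delta$. Since $6\delta<1$, the map $h\mapsto e(h)$ is additive, say $e(h)=eh$. So for each $h$, the local function $v'(m)=v(m)-em$ satisfies $v'(m+h)=v'(m)$ on a set of density at least $1-2\delta$. Averaging over $h$ and using ergodicity, we find that the squares of the densities of the level sets of $v'$ sum to at least $1-2\delta$. Hence one level set has density at least $1-2\delta$.
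\end{proof}

\subsection{One prime}
Fix $p=p_l$ and write $g=g_l$. Two affine functions $\Z\to\F_p$ that agree on $p$ consecutive integers, apart from two of them, are equal. Applying this twice, we see that the values of $c\,f_p(m-z)$ on $p^2$ consecutive integers determine $c\in\F_p^\times$ and $z\in\Z/p^2\Z$. This remains true if we discard the values at $m\equiv z\pmod{p^2}$, which are not well defined, and the values on one further class modulo $p^2$.

We use the following classification of exact solutions. It consists of the initial structure theorem and the first-order case of the intermediate structure theorem in \cite[Section 4]{GT23}, with the columns renumbered.

\begin{theorem}[Greenfeld--Tao]\label{thm:GT}
Let $p>48$ be a prime with $p^2\mid N$. Suppose that every word of $g\colon\{1,\dots,N\}\times\Z\to\F_p^\times$ satisfies Definition \ref{def:adm}(i) for the prime $p$. Then one of the following holds.
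\begin{itemize}
\item[(A)] There is $(A,C)\in\F_p^2\setminus\{0\}$ with $g(n,m)=An+C$ whenever $An+C\neq0$.
\item[(B)] There are $c\in\F_p^\times$ and $\theta\in\Z^2$ such that
\begin{equation}\label{eq:model}
g(n,m)=c\,f_p(m-\ell_n(\theta))\qquad\text{whenever }m\not\equiv\ell_n(\theta)\pmod{p^2}.
\end{equation}
\end{itemize}
\end{theorem}

By compactness and translation, there is an absolute $R_0$ such that if all points of $y+[-R_0,R_0]^2$ are valid, then (A) or (B) holds on the cells with $|m-\ell_n(y)|\leq2p^2$. We then say that $y$ has \emph{type A} or \emph{type B}. In every zoom, the points having no type form a set of upper density $O(\eps)$.

Say that column $n$ is \emph{flat at $m$} if $g(n,\cdot)$ is constant on $[m,m+p)$. If $y$ has type B, then no column $n$ is flat at $\ell_n(y)$. If $y$ has type A, then all columns outside one class modulo $p$ are flat there.

\begin{lemma}[Self-correction]\label{lem:self}
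Suppose that, in some zoom, two adjacent columns are each flat on a set of density at most $1/40$. Then there are $c$ and $\theta$ such that \eqref{eq:model} holds in each column of this zoom outside a set of density at most $C_0\eps$, where $C_0$ is absolute.
\end{lemma}

We then call $\theta\bmod p^2$ the \emph{centre} of the zoom for $p$, and we call the cells where \eqref{eq:model} fails \emph{exceptional}.

\begin{proof}
Let $\alpha$ be the upper density of the points that are not of type B. At a point of type A, one of the two given columns is flat, so $\alpha\leq1/20+O(\eps)\leq1/10$. Each column is flat on a set of density at most $\alpha$. At a point of type A, two adjacent columns among the first four are flat. By independence $\alpha\leq3\alpha^2+O(\eps)$, and so $\alpha=O(\eps)$.

If $g(n,m')=c\,f_p(m'-z)$ for all $m'$ with $|m'-m|\leq p^2$ and $m'\not\equiv z\pmod{p^2}$, put $(c_n(m),z_n(m))=(c,z)$. Otherwise put $(c_n(m),z_n(m))=(1,0)$. These are local functions. At a point $y$ of type B with parameters $c,\theta$, their values at both $\ell_n(y)$ and $\ell_n(y)+1$ are $(c,\ell_n(\theta))$.

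By independence, $c_2$ is constant outside a set of density $O(\eps)$. At points of type B we also have
\[
z_n(\ell_n(y))-2z_{n+1}(\ell_{n+1}(y))=-z_{n+2}(\ell_{n+2}(y)).
\]
By Lemma \ref{lem:blr} with $d=(n+2,-1)$, the function $z_{n+1}$ is affine outside a set of density $O(\eps)$. Its slope is zero, because $z_{n+1}(m+1)=z_{n+1}(m)$ for most $m$. Taking $n=1,2$, and noting that $\ell_2(\theta)$ and $\ell_3(\theta)$ determine $\theta$, we conclude that all points outside a set of upper density $O(\eps)$ have type B with the same parameters. The claim follows.
\end{proof}

\begin{lemma}[Centres at all scales]\label{lem:centre}
Let $p'$ be the other prime, and let $R\geq0$. There is a residue class of points $y_0$ modulo $p^{R+2}$ for which the zoom at $y_0$ by $p^a(p')^b$ has centre $0$ for $p$, whenever $0\leq a\leq R$ and $b\geq0$.
\end{lemma}

\begin{proof}
We first show that $U$ itself has a centre. Let $\lambda(t)=\pi_l(t)\bmod p$. This periodic function takes each value on a set of density $1/p$. If $y$ is valid and $\lambda(t)\neq0$, then by Definition \ref{def:adm}(i),(iii) the equation
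\begin{equation}\label{eq:slope}
g(n+1,\ell_{n+1}(y))-g(n,\ell_n(y))=\lambda(t)
\end{equation}
fails for at most two values $n\in\{1,\dots,p\}$. So for some $n$ it fails on a set of density at most $\delta=3/p+\eps$. By Lemma \ref{lem:blr} with $d=e_1$, columns $n$ and $n+1$ are each affine outside a set of density $2\delta$. Thus \eqref{eq:slope} holds for these affine functions outside a set of density $5\delta$. This forces their slopes to be equal, since $\lambda$ does not depend on $x$, and non-zero, since $\lambda$ is equidistributed. So both columns are flat on sets of density at most $2\delta p/(p-1)<1/40$, and Lemma \ref{lem:self} applies.

A zoom with centre $\theta$ acquires centre $0$ when we move its base point by $\theta$. Now take a zoom with centre $0$, and zoom in further at its origin.

If we zoom by $p'$, then \eqref{eq:model} persists with $\theta=0$ and a new constant $c$, outside a set of density $O(\eps)$. Lemma \ref{lem:self} applies and restores the bound $C_0\eps$. Comparing the two descriptions on an interval where both hold, we see that the centre is again $0$.

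If we zoom by $p$, then $g(n,m)=cm$ for all $m$ prime to $p$, outside a set of density $O(\eps)$. Again Lemma \ref{lem:self} applies, and the new centre $\theta'$ satisfies $\theta'\equiv0\pmod p$. In the coordinates of the old zoom, move the base point by $p\theta'$. This is a multiple of $p^2$, so the old centre is unchanged, and the new one becomes $0$. The lemma follows by induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:robust}}
Fix $R\geq r$. By Lemma \ref{lem:centre} and the Chinese remainder theorem, we can translate $U$ so that, for all $a,b\leq R$, the zoom $U_{a,b}$ at the origin by $p_1^ap_2^b$ has centre $0$ for both primes. The translation only changes the permutations $\pi_l$.

Call a point $y=(x,t)$ of $U_{a,b}$ \emph{regular} if it is valid, $t$ is coprime to $q$, and no cell $(n,\ell_n(y))$ is exceptional for either prime. Fix a class of rows modulo $Q_1Q_2$ that is coprime to $q$. On this class each $\ell_n$ is equidistributed. Hence the irregular points have relative upper density $O(\eps)$ in it, uniformly in $r$.

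Let $y$ be regular, and take a witness for its word. Then $f_{p_l}(An+B)=c_l\,f_{p_l}(x+nt)$ whenever both arguments are non-zero modulo $p_l^2$. By the uniqueness remarks before Theorem \ref{thm:GT}, $A$ is coprime to $q$, and the forms $An+B$ and $x+nt$ have the same zero modulo $p_l^2$. Therefore
\begin{equation}\label{eq:pips}
w(n,\ell_n(y))=w_{\nu(\ell_n(y))}\qquad\text{whenever }\nu(\ell_n(y))\in\{0,e_1,e_2\}.
\end{equation}

Suppose that $\rho$, $\rho'$ and $\rho'-\rho$ are units modulo $q$. By \eqref{eq:pips} and independence, $w(1,\cdot)$ on the class $\rho$ and $w(2,\cdot)$ on the class $\rho'$ agree with a common constant outside sets of density $O(\eps)$. The bipartite graph of such pairs $(\rho,\rho')$ is connected. So there is a pip $\cT(a,b)$ such that, in $U_{a,b}$, we have $w(1,m)=w(2,m)=\cT(a,b)$ for all $m$ coprime to $q$ outside a set of density $O(\eps)$.

Suppose that $(a,b)+e_l\in[0,R]^2$. The points for which $t$ and $\ell_1(y)$ are coprime to $q$ and $\nu(\ell_2(y))=e_l$ have a positive absolute density. So one of them is regular and satisfies
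\[
w(1,\ell_1(y))=\cT(a,b),\qquad w(2,\ell_2(y))=\cT((a,b)+e_l).
\]
By \eqref{eq:pips} and Definition \ref{def:adm}(ii), this pair lies in $\cR_l$.

It remains to identify the bottom row. Let $a\leq R$, and take any class $t$ modulo $Q_1$ that is prime to $p_1$. Extend it to a class modulo $Q_1Q_2$ such that $p_2\nmid t$ and $\pi_2(p_1^at)\neq0$. This class of rows of $U_{a,0}$ contains a regular point with $\ell_1(y)$ coprime to $q$ and $w(1,\ell_1(y))=\cT(a,0)$. By Definition \ref{def:adm}(iv),
\[
\cT(a,0)=\omega(\pi_1(p_1^at)).
\]
So $\omega\circ\pi_1$ is constant on each set of residues modulo $Q_1$ with a given valuation. It takes the value $\omega_2$ exactly once, necessarily at $0$. It takes the value $\omega_0$ as many times as there are units. Since the units make up more than half of the residues, it does so exactly on the units. Hence $\omega\circ\pi_1=\omega$, and $\cT$ satisfies \eqref{eq:bottom} for $a\leq R$.

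We have solved the problem on $[0,R]^2$ for every $R\geq r$. By compactness, $r$ is solvable. \qed

\section{Encoding the puzzle by inequalities}\label{sec:ineq}

Encode the letters of $\Sigma$ by binary strings of a fixed length. A word then becomes a vector $b=(b_X)\in\{0,1\}^J$, where each of the $J$ \emph{variables} $X$ belongs to a column $n_X$. Let $\cA_\kappa\subset\{0,1\}^J$ be the set of codes of $\kappa$-admissible words. If some $\cA_\kappa$ is empty, then $r$ is not solvable by Lemma \ref{lem:exact}, and our reduction outputs a fixed non-tile. We assume from now on that this does not happen.

Let $M\geq3$ be a large absolute constant, to be chosen in Lemma \ref{lem:unif}. To each variable $X$ assign a set $\cP_X$ of $M$ primes larger than $\max(q,3M,2J^2+2)$, with these sets pairwise disjoint. Put
\[
\cP=\bigcup_X\cP_X,\qquad \cQ=\cP\cup\{Q_1,Q_2\},\qquad P'=\prod_{p\in\cP}p,\qquad P=P'Q_1Q_2 .
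\]
The elements of $\cQ$ are pairwise coprime. For each $p\in\cP$, choose a function $\beta_p\colon\Z/p\Z\to\{-1,0,1\}$ that takes each of the values $\pm1$ exactly $\lfloor p/4\rfloor$ times. Define the $P$-periodic functions
\begin{equation}\label{eq:s}
W_X(t)=\sum_{p\in\cP_X}\beta_p(t),\qquad s(t)=-\min_{b\in\cA_{(t,t)}}\sum_Xb_XW_X(t).
\end{equation}

We need three pieces of terminology.
\begin{itemize}
\item For $p\in\cP_X$, let $v_p=(-n_X,1)$. A \emph{$p$-wave} is a bounded function $\varphi\colon\Z^2\to\R$ with $\Phi_p(v_p)*\varphi=0$.
\item A function on $\Z$ is \emph{balanced} if it is a sum, over $Q\in\cQ$, of $Q$-periodic functions of mean zero.
\item A \emph{relabelling} is a permutation $\pi$ of $\Z/P\Z=\prod_{Q\in\cQ}\Z/Q\Z$ that is a product of permutations $\pi_Q$ of the factors.
\end{itemize}

\begin{proposition}[One inequality at each point]\label{prop:ineq}
Consider functions $a\colon\Z^2\to\N$ of the form
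\begin{equation}\label{eq:form}
a(x,t)=s(\pi(t))+\psi(t)+\sum_{p\in\cP}\varphi_p(x,t),
\end{equation}
where $\pi$ is a relabelling, $\psi$ is balanced and each $\varphi_p$ is a $p$-wave. Such a function exists if and only if $r$ is solvable. In that case one can take $\pi$ to be the identity, $\psi=0$ and $a\leq JM$.
\end{proposition}

Suppose that $r$ is solvable. Let $b_X(m)$ be the bits of the array in Lemma \ref{lem:exact}, and put $\varphi_p(x,t)=b_X(x+n_Xt)\beta_p(t)$ for $p\in\cP_X$. Then
\begin{equation}\label{eq:tied}
a(x,t)=s(t)+\sum_Xb_X(x+n_Xt)\,W_X(t),
\end{equation}
and $0\leq a\leq JM$ by \eqref{eq:s}.

For the converse we need three lemmas. They use only the sizes of the level sets of the $\beta_p$, so they remain true when $\beta_p$ is replaced by $\beta_p\circ\pi_p$. Call $t$ a \emph{zero row} if $W_X(t)=0$ for every $X$.

\subsection{Zero rows and uniformity}

\begin{lemma}\label{lem:measure}
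There is a probability measure on $\Z/P'\Z$ whose support is exactly the set of zero rows, and whose image in each $\Z/p\Z$, $p\in\cP$, is uniform.
\end{lemma}

\begin{proof}
We treat the variables $X$ independently. Let $\eta_p=4\lfloor p/4\rfloor/p-1$, so that $\sum_{p\in\cP_X}|\eta_p|<1$. For $I\subset\cP_X$, let $\sigma_p(I)$ be $1$ if $p\in I$ and $-1$ otherwise. Under the uniform measure on subsets of even size, the $\sigma_p$ are orthonormal with mean zero, since $M\geq3$. Sample an even subset $I$ from this measure weighted by $1+\sum_p\eta_p\sigma_p(I)$. Then $p\in I$ with probability $2\lfloor p/4\rfloor/p$.

Split $I$ uniformly at random into two equal halves. Choose $t\bmod p$ uniformly from $\beta_p^{-1}(1)$, $\beta_p^{-1}(-1)$ or $\beta_p^{-1}(0)$, according as $p$ lies in the first half, in the second half, or outside $I$.
\end{proof}

\begin{lemma}[Rigidity on zero rows]\label{lem:tie}
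Let $z\in\mathbb C\setminus\{0\}$. For each $X$, let $h_X$ be a sum of $p$-periodic functions, $p\in\cP_X$. If $u(t)=\sum_Xz^{n_Xt}h_X(t)$ vanishes on all zero rows $t\in\Z$, then $u(t)=\sum_Xc_Xz^{n_Xt}W_X(t)$ for some constants $c_X$.
\end{lemma}

\begin{proof}
Put $\Gamma_X=\prod_{p\in\cP_X}\Z/p\Z$ and $Z_X=\{W_X=0\}\subset\Gamma_X$. Call a function on $\Gamma_X$ \emph{additive} if it is a sum of functions of one coordinate. By Chebotarev's theorem (see \cite{tao}), any $d$ distinct characters of $\Z/p\Z$ are linearly independent on any set of size at least $d$. In particular, any $J^2+1$ of them are independent on $B_p=\beta_p^{-1}(0)$.

\emph{Claim.} If $h$ is additive, $T$ is a linear combination of at most $J$ characters of $\Gamma_X$, and $h+T$ vanishes on $Z_X$, then $h+T$ is a multiple of $W_X$.

For each $p$, consider the trivial character together with the $p$-components of the characters in $T$, and choose linear functionals on $\mathbb C^{B_p}$ dual to them. Let $\chi$ be a character in $T$ with at least two non-trivial components. The corresponding tensor product of functionals annihilates $h$ and extracts the coefficient of $\chi$. Since $\prod_pB_p\subset Z_X$, this coefficient is zero. Hence $h+T=\sum_pg_p$ is additive.

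Since $h+T$ vanishes on $Z_X$, each $g_p$ is constant on each level set of $\beta_p$. Write these constants as $g_p^+,g_p^0,g_p^-$. Then $\sum_pg_p^0=0$, and $g_p^+-g_p^0=g_{p'}^0-g_{p'}^-$ whenever $p\neq p'$. As $M\geq3$, all of these differences are equal, which proves the claim.

The set of zero rows is $P'$-periodic. By a Vandermonde argument, we may therefore treat separately each group of variables on which $z^{n_XP'}$ is constant. After dividing by a common exponential, we have $u=\sum_X\chi_Xh_X$, where the $\chi_X$ are characters of $\prod_X\Gamma_X$, and $u$ vanishes on $\prod_XZ_X$.

Fix $X$, and freeze each other coordinate at a point of $Z_{X'}$. The claim gives $h_X=c_XW_X-T_X$, where $T_X$ involves at most $J$ characters. Then $u-\sum_Xc_X\chi_XW_X$ is a combination of at most $J^2$ characters that vanishes on $\prod_{p\in\cP}B_p$. By Chebotarev's theorem again, it is zero.
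\end{proof}

For $b\in\{0,1\}^J$, let $S_b\subset\Z/P'\Z$ be the set of $t$ such that $(1-2b_X)W_X(t)>0$ for all $X$. Put $g_b=\1_{S_b}-2^{-J}$.

\begin{lemma}[Uniformity of the signs]\label{lem:unif}
If $M$ is large enough, then $\|g_b\|_{U^N(\Z/P'\Z)}\leq4^{-J}\eps$ for every $b$, whatever the choice of the primes and of the $\beta_p$.
\end{lemma}

\begin{proof}
By the definition of the Gowers norm,
\[
\|g_b\|_{U^N}^{2^N}=\E_{t\in\Z/P'\Z,\ h\in(\Z/P'\Z)^N}\prod_{\xi\in\{0,1\}^N}g_b(t+\xi\cdot h).
\]
The random vectors $(\beta_p(t+\xi\cdot h))_\xi$, $p\in\cP$, are independent. The entries of each one are bounded and pairwise independent, with mean zero and a common variance at least $1/3$. By the multivariate central limit theorem, the $2^NJ$ variables $W_X(t+\xi\cdot h)$, once normalized, converge jointly to independent standard Gaussians as $M\to\infty$. This holds along every sequence of choices. Their signs become independent and uniform, so the average tends to zero.
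\end{proof}

\subsection{Proof of Proposition \ref{prop:ineq}}
Let $a$ be as in \eqref{eq:form}. We replace $\beta_p$, $W_X$ and $s$ by their compositions with $\pi$. We also absorb the $p$-periodic part of $\psi$ into $\varphi_p$ for each $p\in\cP$, so that $\psi$ is $Q_1Q_2$-periodic with mean zero.

The orbit closure of $(\varphi_p)_{p\in\cP}$ under $\Z\times P\Z$ is compact, and all our hypotheses hold throughout it. So we may take the $\varphi_p$ to be random, with a joint law that is invariant under this group.

The expectation $\E\varphi_p(x,t)$ is then a $p$-periodic function of $t$ with mean zero, and $s$ vanishes on zero rows. Fix $t$ modulo $Q_1Q_2$, and average $\E a(0,t)\geq0$ over $t\bmod P'$ using Lemma \ref{lem:measure}. The result is $\psi(t)$. Thus $\psi\geq0$, and so $\psi=0$. It follows that $a$ vanishes almost surely on every zero row. The same is therefore true of $u=a-s=\sum_p\varphi_p$.

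Let $S$ be the unitary operator on $L^2$ induced by the horizontal shift. For $p\in\cP_X$, the function $t\mapsto\varphi_p(-n_Xt,t)$ is $p$-periodic. Hence
\[
u(0,t)=\sum_XS^{n_Xt}h_X(t),
\]
where $h_X$ is a sum of $p$-periodic $L^2$-valued functions, $p\in\cP_X$. Choose a row $t_X$ on which $W_X=1$ and all other $W_{X'}$ vanish. By the spectral theorem we may apply Lemma \ref{lem:tie} with $S$ in place of $z$, and we obtain
\[
u(0,t)=\sum_XW_X(t)\,S^{n_X(t-t_X)}u(0,t_X).
\]
In other words, \eqref{eq:tied} holds almost surely with $b_X(m)=u(m-n_Xt_X,t_X)\in\Z$.

On the row $t_X$ we have $s\leq0$, so $b_X\geq0$. On a row where $W_X=-1$ and all other $W_{X'}$ vanish we have $s\leq1$, so $b_X\leq1$. Thus the $b_X$ form a stationary process of bits. Fix a generic realization for which \eqref{eq:tied} holds. Decode it to an array $U$, assigning a fixed letter to any string that is not a code.

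We check the hypothesis of Theorem \ref{thm:robust}. By subdividing, it suffices to consider a coset $Y$ of $D\Z^2$, where $D=p_1^ap_2^b$ is a multiple of $Q_1Q_2$. On $Y$ the label $\kappa=(\pi_{Q_1}(t),\pi_{Q_2}(t))$ is constant. For $b\notin\cA_\kappa$, let $Y_b$ be the set of points of $Y$ at which $(b_X(x+n_Xt))_X=b$. These sets contain all the invalid points of $Y$.

If $t\in S_b$, then $b$ is the unique minimizer of $\sum_Xb'_XW_X(t)$ over $b'\in\{0,1\}^J$. So a point of $Y_b$ in such a row would have $a<0$. Hence $g_b(t)=-2^{-J}$ throughout $Y_b$.

On $Y$, the indicator of $Y_b$ is a product $\prod_{n=1}^Nu_n(\ell_n(y))$ with $|u_n|\leq1$. Replace $y$ by $y+D\sum_nh_n(-n,1)$ and average over $h\in\{1,\dots,P'\}^N$. The $n$-th factor does not depend on $h_n$, and $D$ is invertible modulo $P'$. So $N$ applications of the Cauchy--Schwarz inequality (the box norm inequality; see \cite{gowers}) give
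\[
\Big|\E_h\,g_b\Big(t+D\sum_nh_n\Big)\prod_nu_n\Big|\leq\|g_b\|_{U^N}\leq4^{-J}\eps .
\]
Averaging over $y$ in large boxes shows that $Y_b$ has relative upper density at most $2^{-J}\eps$. Summing over $b$ and applying Theorem \ref{thm:robust}, we conclude that $r$ is solvable. \qed

\section{Forcing the periodic term}\label{sec:force}

The term $s$ in \eqref{eq:form} is not translation invariant. We now make it a consequence of translation invariant equations. In this section, implied constants may depend on $r$, and they can be computed from $r$. The parameter $H$ is chosen sufficiently large in terms of them.

Choose a prime $m_*\geq H$ and integers $\gamma_{Q,i}$, for $Q\in\cQ$ and $i\in\Z/Q\Z$, with the following two properties.
\begin{itemize}
\item[(G1)] We have $(1+\max|s|)\,m_*\leq\gamma_{Q,i}\leq(2+\max|s|)\,m_*$.
\item[(G2)] The numbers $m_*$ and $\gamma_{Q,i}$ satisfy no non-trivial linear relation with integer coefficients of absolute value at most $H$.
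\end{itemize}
Such numbers exist: take $\gamma_{Q,i}=\lfloor\gamma'_{Q,i}m_*\rfloor$ with $m_*$ large, where $1$ and the real numbers $\gamma'_{Q,i}$ are linearly independent over $\Q$. They can therefore be found by search. For $j\in\Z/P\Z$, put
\begin{equation}\label{eq:mj}
m_j=\sum_{Q\in\cQ}\gamma_{Q,\,j\bmod Q}-s(j)\,m_* .
\end{equation}

Let $\mathcal I=\{*\}\cup\Z/P\Z$. For $\iota\in\mathcal I$ we have $m_*\leq m_\iota=O(m_*)$. Distinct indices give non-proportional linear forms in $m_*$ and the $\gamma_{Q,i}$, with coefficients $O(1)$. So (G2) implies
\begin{equation}\label{eq:gcd}
\gcd(m_\iota,m_{\iota'})=O(m_*/H)\qquad(\iota\neq\iota').
\end{equation}
In particular, $m_*$ is coprime to every $m_j$.

Put $L=\prod_{\iota\in\mathcal I}m_\iota$ and $\lambda_\iota=L/m_\iota$. Let $C_\iota=\lambda_\iota\Z/L\Z$ be the subgroup of $\Z/L\Z$ of order $m_\iota$, and let $\Lambda=L\Z\times P\Z$. We stretch the plane of Section \ref{sec:ineq} horizontally by the factor $\lambda_*$. Accordingly, for $p\in\cP_X$ we put $\tilde v_p=(-n_X\lambda_*,1)$, and we let $\Psi$ be the convolution of all the $\Phi_p(\tilde v_p)$, $p\in\cP$. Finally, let
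\[
G_0=\Psi*\Phi_{Q_1}(e_2)*\Phi_{Q_2}(e_2)*\Phi_L(e_1),\qquad G_1=\Psi*\Delta_{Pe_2},
\]
let $G_2$ be the convolution of $\Psi$ with all the $\Delta_{\lambda_\iota e_1}$, $\iota\in\mathcal I$, and put $k_0=\sum_{Q,i}(P/Q)\gamma_{Q,i}$.

\begin{proposition}[A translation invariant system]\label{prop:system}
The system
\begin{equation}\label{eq:system}
G_0*\mu=k_0,\qquad G_1*\mu=0,\qquad G_2*\mu=0
\end{equation}
has a solution $\mu\colon\Z^2\to\N$ if and only if $r$ is solvable. In that case it has a solution $\mu\leq JM+1$ that is the sum of a $\Lambda$-periodic function and of functions $d_p$, $p\in\cP$, with $\Phi_p(\tilde v_p)*d_p=0$.
\end{proposition}

Let $\Phi$ denote the convolution on $\Z$ of the functions $\1_{\{0,\dots,Q-1\}}$, $Q\in\cQ$. It multiplies constants by $P$. By Fourier expansion, a $P$-periodic function is annihilated by $\Phi$ exactly when it is balanced. If $\mu$ is $\Lambda$-periodic, then $G_0*\mu$ is obtained by applying $\Phi$ to the row sums $\sum_{x\bmod L}\mu(x,t)$.

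Suppose that $r$ is solvable, and take $a$ from \eqref{eq:tied}. Place the value $a(x,t)$ at the point $(\lambda_*x,t)$, and add in row $t$ the indicator of $\lambda_{t\bmod P}\Z$. Call the result $\mu$. The waves are annihilated by $\Psi$. What remains is the $\Lambda$-periodic function
\[
s(t)\,\1_{\lambda_*\Z}(x)+\1_{\lambda_{t\bmod P}\Z}(x),
\]
which $G_1$ and $G_2$ annihilate. By \eqref{eq:mj}, its row sums are $\sum_Q\gamma_{Q,\,t\bmod Q}$, and $\Phi$ maps this function to $k_0$. This proves one direction of the proposition, including its last sentence.

\subsection{Separating the progressions}
Let $\mu\colon\Z^2\to\N$ solve \eqref{eq:system}. Then $\mu\leq k_0$. Put $w=\Psi*\mu$, so that $w\geq\mu$. The bounded function $w$ is annihilated by $\Delta_{Pe_2}$ and by a power of $\Delta_{Le_1}$, so it is $\Lambda$-periodic. Its row sums are at most $k_0=O(m_*)$.

Let $\bar\mu$ be a pointwise limit of averages of $\mu$ over large boxes in $\Lambda$. Then $\bar\mu$ is $\Lambda$-periodic and non-negative, and $\Psi*\bar\mu=w$. In particular $\bar\mu\leq w$. Since $w$ takes integer values, each row of $\bar\mu$ has $O(m_*)$ non-zero entries modulo $L$.

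Every character $\chi$ in the Fourier expansion of $\bar\mu$ is trivial on some $\lambda_\iota e_1$. If $\chi$ occurs in $w$, this follows from $G_2*\mu=0$. Otherwise $\chi(\tilde v_p)^p=1$ for some $p\in\cP_X$, and so $\chi(\lambda_*e_1)^{n_XP}=1$. As also $\chi(\lambda_*e_1)^{m_*}=1$, and $m_*$ is a large prime, we get $\chi(\lambda_*e_1)=1$. Thus each row of $\bar\mu$ satisfies the hypotheses of the following lemma.

\begin{lemma}[Sparse sums of progressions]\label{lem:sparse}
Let $u\colon\Z/L\Z\to[0,\infty)$ have support of size $O(m_*)$, and suppose that $u$ is a sum of $C_\iota$-invariant functions, $\iota\in\mathcal I$. Then $u=\sum_\iota u_\iota$, where each $u_\iota$ is non-negative, $C_\iota$-invariant and supported on $O(1)$ cosets of $C_\iota$.
\end{lemma}

\begin{proof}
Fix $x$, and choose $h_\iota\in C_\iota$ uniformly and independently. The hypothesis gives
\[
\sum_{I\subset\mathcal I}(-1)^{|I|}\,u\Big(x+\sum_{\iota\in I}h_\iota\Big)=0 .
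\]
If $|I|\geq2$, then by \eqref{eq:gcd} the argument of $u$ is uniformly distributed on a set of size $\gg Hm_*$. So $u(x)=\sum_\iota u(x+h_\iota)$ with probability $1-O(1/H)$. The summands are independent. Hence each of them takes a single value $u_\iota(x)$ with probability $1-O(1/H)$. These values have all the required properties.
\end{proof}

Applying the lemma to the rows $0\leq t<P$, we write $\bar\mu=\sum_\iota u_\iota$ with each $u_\iota$ non-negative and $\Lambda$-periodic. A \emph{sheet} is a coset of $\lambda_*\Z\times\Z$. Modulo $L$, it consists of $m_*$ vertical lines. Call a sheet \emph{heavy} if it meets the support of $u_*$. There are $O(1)$ heavy sheets. A coset of $C_j$ meets a coset of $C_*$ in at most one point. So in any sheet, the functions $u_j$ with $j\in\Z/P\Z$ are supported on $O(1)$ vertical lines modulo $L$.

\begin{lemma}
For each $j\in\Z/P\Z$, the function $u_j$ takes integer values.
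\end{lemma}

\begin{proof}
Consider a sheet that is not heavy. In it, $\bar\mu$ is supported on $O(1)$ of the $m_*$ vertical lines. So the sheet contains a vertical strip, much wider than the support of $\Psi$, on which both $\bar\mu$ and $w=\Psi*\bar\mu$ vanish. Then $\mu$ vanishes there too. The difference $\mu-\bar\mu$ is annihilated by $\Psi$, and each factor of $\Psi$ is a recurrence in a non-vertical direction. Removing the factors one at a time, we deduce that $\mu=\bar\mu$ on the whole sheet.

Now take a coset of $C_j$, in some row, on which $u_j\neq0$. Of its $m_j$ points, $O(1)$ lie in heavy sheets. By \eqref{eq:gcd}, $O(m_*/H)$ of them lie in the support of some $u_{j'}$ with $j'\neq j$. At any remaining point we have $u_j=\bar\mu=\mu\in\N$.
\end{proof}

\subsection{Reading off the relabelling}
Let $n_\iota(t)=m_\iota^{-1}\sum_{x\bmod L}u_\iota(x,t)$. Then $n_\iota=O(1)$, and $n_j(t)\in\N$ for $j\in\Z/P\Z$. The function $\Psi*u_*=w-\sum_j\Psi*u_j$ is integer-valued and $C_*$-invariant, so $\Phi*n_*$ is integer-valued as well. Put
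\[
N_{Q,i}=\sum_{j\equiv i\ (\mathrm{mod}\ Q)}n_j .
\]
By \eqref{eq:mj}, the equation $G_0*\bar\mu=k_0$ reads
\[
\sum_{Q,i}\gamma_{Q,i}\,\Phi*\Big(N_{Q,i}-\frac1Q\Big)+m_*\,\Phi*\Big(n_*-\sum_js(j)n_j\Big)=0 .
\]
For each $t$, this is a linear relation with integer coefficients of size $O(1)$. By (G2), all the coefficients vanish. So the functions $N_{Q,i}-1/Q$ and $n_*-\sum_js(j)n_j$ are balanced.

Write $N_{Q,i}$ as a constant plus a sum of $Q'$-periodic functions, $Q'\in\cQ$, each having minimum zero. By the Chinese remainder theorem, the constant and all these functions take values in $\N$. Taking means gives
\[
\frac1Q=c+\sum_{Q'\in\cQ}\frac{c_{Q'}}{Q'}\qquad\text{with }c,c_{Q'}\in\N .
\]
The moduli are pairwise coprime, so $c_Q=1$ and all the other terms vanish. Thus $N_{Q,i}$ is the indicator of one residue class modulo $Q$.

The function $\sum_jn_j=\sum_iN_{Q,i}$ is $Q$-periodic for every $Q\in\cQ$, and it has mean one. So it is identically one. For each $t$ there is therefore exactly one index $j=\pi(t)$ with $n_j(t)=1$. The description of the $N_{Q,i}$ shows that $\pi$ is a relabelling. Moreover,
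\[
n_*=s\circ\pi+\psi\qquad\text{with $\psi$ balanced.}
\]

\subsection{End of the proof of Proposition \ref{prop:system}}
The bounded function $d=\mu-\bar\mu$ is annihilated by $\Psi$. We claim that $d=\sum_pd_p$, with $d_p$ bounded and $\Phi_p(\tilde v_p)*d_p=0$. Indeed, take an ultrafilter limit of averages along $p\tilde v_p\Z$, and then apply $\delta_0-p^{-1}\Phi_p(\tilde v_p)$. This operator commutes with translations, and it projects the bounded functions onto the kernel of $\Phi_p(\tilde v_p)$. Subtracting the projection of $d$ removes one factor of $\Psi$, and the claim follows by induction.

In each heavy sheet, choose a vertical line $x=c$ that avoids the support of every $u_j$, $j\in\Z/P\Z$. Choose an integer $\rho$ with $\rho\equiv1\pmod P$ and $\rho\equiv0\pmod{m_*}$, and put
\[
a(x,t)=\sum_c\mu(c+\lambda_*\rho x,\ \rho t)\in\N .
\]
As $L\mid\lambda_*\rho$, the contribution of $\bar\mu$ to this sum is $\sum_cu_*(c,t)=n_*(t)$. The contribution of $d_p$ is a $p$-wave, because $d_p$ is $p\tilde v_p$-periodic and $\rho\equiv1\pmod p$. So $a$ has the form \eqref{eq:form}, and $r$ is solvable by Proposition \ref{prop:ineq}. \qed

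\section{From a system of equations to a single tile}\label{sec:single}

\subsection{Replacing functions by sets}

\begin{lemma}\label{lem:sets}
One can compute finite sets $F_0,\dots,F_u\subset\Z^2$ of equal size, and an integer $k$, with the following properties. Every solution of
\begin{equation}\label{eq:joint}
\1_{F_i}*\mu=k\qquad(0\leq i\leq u)
\end{equation}
solves \eqref{eq:system}. If $r$ is solvable, then the solution described in Proposition \ref{prop:system} solves \eqref{eq:joint}.
\end{lemma}

\begin{proof}
The function $G_0$ is a convolution of factors of the form $\Phi_Q(v)$. Replace each factor by $\Phi_Q(\rho v)$, where the integers $\rho\equiv1\pmod{LP}$ are large and increase rapidly from one factor to the next. The result is the indicator of a set $E\ni0$ of size $\sum_yG_0(y)$, which we call a \emph{spread set}. We can make $E\setminus\{0\}$ avoid any prescribed finite set. The new factors still annihilate the $d_p$, and they act on $\Lambda$-periodic functions as the old ones did. So the solution described in Proposition \ref{prop:system} satisfies $\1_E*\mu=k_0$.

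Let $G$ be one of $G_0,G_1,G_2$. At each point where $G$ has a positive value $c$, subtract $c$ spread sets translated to that point. The result is non-positive. Then, at each point where the value is $-c<0$, add $c$ spread sets translated to that point, choosing each so that its other points are new. The result is the indicator of a set.

Take the three sets obtained in this way, together with all the spread sets used. Each of these sets $F$ has size divisible by $|E|$. The equations $\1_F*\mu=k_0|F|/|E|$ hold for the solution in Proposition \ref{prop:system}, and together they imply \eqref{eq:system}.

Finally, bring all these sets to a common size by adding to each at least one disjoint translate of a fixed spread set $E_0$. Include two further enlargements of $E_0$, in which one of the added translates is moved by $e_1$ and by $e_2$ respectively. The resulting equations \eqref{eq:joint} force $\1_{E_0}*\mu$ to be constant, and hence equal to $k_0$. The added translates can then be subtracted again.
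\end{proof}

\subsection{Interleaving}

\begin{lemma}\label{lem:stack}
Given non-empty finite sets $F_0,\dots,F_u\subset\Z^2$ of equal size and an integer $k\geq1$, one can compute a finite set $F\subset\Z^2$ with the following properties. If \eqref{eq:tile} has a solution with values in $\N$, then so does \eqref{eq:joint}. If \eqref{eq:joint} has a solution with values in $\{0,\dots,K\}$, then so does \eqref{eq:tile}.
\end{lemma}

\begin{proof}
Let $c_\alpha=2^\alpha-1$ for $0\leq\alpha\leq A$, and let $D=c_A$. The differences $c_\alpha-c_{\alpha'}$ with $\alpha\neq\alpha'$ are all distinct. For $c_\alpha\leq c<c_{\alpha+1}$, put $F^{(c)}=F_0$ if $\alpha$ is even, and $F^{(c)}=F_{i(\alpha)}$ if $\alpha$ is odd. We choose $A$ and the indices $i(\alpha)$ so that each $i\geq1$ occurs more than $B$ times, where $B$ is specified below. Put $F^{(-1)}=F^{(D)}=\emptyset$ and
\[
F=\{(Dx+c,t):0\leq c<D,\ (x,t)\in F^{(c)}\}.
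\]
For $a\colon\Z^2\to\N$ and $e\in\Z$, write $a_e(x,t)=a(Dx+e,t)$. Then for every $z\in\Z$,
\begin{equation}\label{eq:inter}
(\1_F*a)(Dx+z,t)=\sum_{c=0}^{D-1}(\1_{F^{(c)}}*a_{z-c})(x,t).
\end{equation}
If $\mu$ solves \eqref{eq:joint}, then $a_0=\mu$ and $a_1=\dots=a_{D-1}=0$ defines a solution of \eqref{eq:tile}.

Conversely, let $a$ solve \eqref{eq:tile}. Subtracting \eqref{eq:inter} at $z-1$ from \eqref{eq:inter} at $z$ gives
\begin{equation}\label{eq:jump}
\sum_{\alpha=0}^AH_\alpha*a_{z-c_\alpha}=0,\qquad\text{where }H_\alpha=\1_{F^{(c_\alpha)}}-\1_{F^{(c_\alpha-1)}} .
\end{equation}
Fix $e\in\Z$, $y\in\Z^2$ and $i\geq1$. Consider the indices $e'$ with $|e'-e|\leq D$ for which $a_{e'}$ is non-zero somewhere on $y-\bigcup_jF_j$. The corresponding translates of $F$ lie in a box with $O(D)$ points, and each has at least $D$ points. Each translate arises from at most three indices. Since every point is covered $k$ times, the number of such indices is at most some $B$. This bound is computable from $k$ and the $F_j$, and does not depend on $D$.

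For each odd $\alpha<A$ with $i(\alpha)=i$, evaluate \eqref{eq:jump} at $y$ with $z=e+c_\alpha$. One term is $(\1_{F_i}-\1_{F_0})*a_e(y)$. The others involve the indices $e+c_\alpha-c_{\alpha'}$, and no such index occurs for two different $\alpha$. As there are more than $B$ choices of $\alpha$, for one of them all the other terms vanish.

Hence $\1_{F_i}*a_e=\1_{F_0}*a_e$ for all $i$ and $e$. By \eqref{eq:inter} with $z=D-1$, the function $\mu=a_0+\dots+a_{D-1}$ solves \eqref{eq:joint}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K=JM+1$, which does not depend on $r$. Given $r$, Proposition \ref{prop:system} and Lemmas \ref{lem:sets} and \ref{lem:stack} produce a pair $(F,k)$ in finite time. If $r$ is solvable, then \eqref{eq:tile} has a solution with values in $\{0,\dots,K\}$. If $r$ is not solvable, then it has no solution with values in $\N$. Since solvability is undecidable, both assertions follow.
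\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plane}]
Let $\Omega=F+[0,1)^2$. A solution of \eqref{eq:tile} gives a $k$-fold tiling of $\R^2$ by $\Omega$. Conversely, suppose that a multiset $T$ gives such a tiling. Choose $z\in\R^2$ so that every point of $z+\Z^2$ is covered exactly $k$ times. Let $a(y)$ be the number of $\tau\in T$ with $\lceil\tau-z\rceil=y$, rounding in each coordinate. For $y'\in\Z^2$, we have $z+y'\in\Omega+\tau$ exactly when $y'-\lceil\tau-z\rceil\in F$. So $a$ solves \eqref{eq:tile}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
For $A\subset\Z^2\times G_0$, let $a(y)$ be the size of the fibre of $A$ over $y$. Then $\1_{F\times G_0}*\1_A=k$ is equivalent to \eqref{eq:tile}, and $a$ can be any function with values in $\{0,\dots,|G_0|\}$. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Further discussion and open problems}

\subsection{Small multiplicities}
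Theorem \ref{thm:main} fails for $K'=1$ by \cite{GT25}. Our constant $K$ is large mainly because the weights $W_X$ have to obey a central limit theorem.

\begin{question}
Is it decidable whether \eqref{eq:tile} has a solution with values in $\{0,1,2\}$?
\end{question}

If the reduction in this paper could be carried out with $K=2$, then $\Z^2$ would be the only finitely generated Abelian group of rank at least two in which multi-tilings without repetitions are decidable.

\subsection{Fixed level}
The level in our reduction grows with the input, since it is the level that encodes the generic densities of Section \ref{sec:force}.

\begin{question}
Is there a fixed $k$ for which tilings of $\Z^2$ at level $k$ are undecidable? Is there an aperiodic tile at level $2$?
\end{question}

\subsection{Connected tiles}
The sets built in Section \ref{sec:single} are highly disconnected. At level one, this can be repaired in three dimensions \cite{DL}, but those arguments use room that the plane does not offer.

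\begin{question}
Does Theorem \ref{thm:main} hold when $F$ is required to be a polyomino?
\end{question}

\end{document}
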